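\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inrad}{inrad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Volume and Inradius Bounds for Billiard Trajectories, with and without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every bounded smooth domain $\Omega\subset\R^n$, convex or not, has a periodic billiard trajectory of length at most $4\sqrt{2n}\,\Vol(\Omega)^{1/n}$. The order $\sqrt n$ is optimal, and the result extends to Minkowski billiards. We also find the best bound in terms of the inradius for convex bodies in every dimension. For general domains we find its order of growth, and its exact value in dimensions two and three.
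\end{abstract}

\section{Introduction and results}

Periodic billiard trajectories play the role of closed geodesics in a domain with reflecting walls. As in systolic geometry, one would like to know how the size of the domain limits the length of the shortest of them.

Throughout, $n\ge2$, and a \emph{smooth domain} is a bounded connected open set $\Omega\subset\R^n$ with $C^\infty$ boundary. We write $\xi(\Omega)$ for the infimum of the lengths of its periodic billiard trajectories (see Subsection~\ref{sec-mink}). Artstein-Avidan and Ostrover~\cite{AO} proved that a smooth \emph{convex} body $K$ satisfies
\begin{equation}\label{eq-AO}
\xi(K)\le C\sqrt n\,\Vol(K)^{1/n},\qquad \xi(K)\le 2(n+1)\inrad(K),
\end{equation}
where $C$ is a universal constant. We remove convexity from the first inequality and find the sharp form of the second. Let $B$ be the Euclidean unit ball.

\begin{theorem}\label{thm-vol}
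For every smooth domain $\Omega\subset\R^n$,
\[
\xi(\Omega)\le 8\sqrt2\,\Bigl(\frac{\Vol(\Omega)}{\Vol(B)}\Bigr)^{1/n}< 4\sqrt{2n}\,\Vol(\Omega)^{1/n}.
\]
\end{theorem}

Since $\xi(B)=4$, the first inequality is within a factor $2\sqrt2$ of the best possible in every dimension. The method also applies to Minkowski billiards, where lengths are measured by the support function of a convex body $T$. We denote the corresponding infimum by $\xi_T$.

\begin{theorem}\label{thm-mink}
For every smooth domain $\Omega\subset\R^n$ and every smooth strictly convex body $T\subset\R^n$,
\[
\xi_T(\Omega)\le \frac{16\sqrt2}{\pi}\,\bigl(n!\,\Vol(\Omega)\Vol(T)\bigr)^{1/n}.
\]
\end{theorem}

This is Viterbo's volume--capacity inequality~\cite{V} in its billiard form, up to a universal constant and with no convexity assumption on the table. With the constant $1$ it fails even for convex tables~\cite{HO}.

Our next result gives the optimal inradius bound for convex bodies.

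\begin{theorem}\label{thm-convex}
For every convex body $K\subset\R^n$,
\[
\xi(K)\le 2\sqrt3\,\frac{n+1}{\sqrt{n+2}}\,\inrad(K).
\]
Equality holds for the regular simplex. Whenever equality holds, $K$ lies in a regular simplex with the same inradius.
\end{theorem}

By approximation, the constant is also optimal among smooth convex bodies. In particular, the simplex does not have the linear growth suggested by the numerical computations reported in~\cite{AO}. Linear growth does occur once convexity is dropped.

\begin{theorem}\label{thm-general}
Let $\kappa_n$ be the supremum of $\xi(\Omega)/\inrad(\Omega)$ over all smooth domains $\Omega\subset\R^n$. Then
\[
(n+1)\sqrt{\frac{2(n+1)}{n}}\ \le\ \kappa_n\ \le\ 2(n+1)-(4-2\sqrt3)\Bigl\lfloor\frac{n+1}{3}\Bigr\rfloor .
\]
The left inequality is an equality for $n=2$ and $n=3$. In every dimension it is witnessed by star-shaped domains.
\end{theorem}

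Thus Theorem~\ref{thm-convex} holds without convexity when $n=2$, and fails without it for every $n\ge3$.

We next recall the earlier work. Benci and Giannoni~\cite{BG} proved that every smooth domain has a periodic billiard trajectory with at most $n+1$ bounce points. Viterbo~\cite{V} obtained a bound $\xi(\Omega)\le C_n\Vol(\Omega)^{1/n}$, and Irie~\cite{I1} a bound $\xi(\Omega)\le C_n\inrad(\Omega)$, with constants depending on $n$. The best result that we know for general domains is the following.

\begin{theorem}[Irie \cite{I2,I3}]
Every smooth domain $\Omega\subset\R^n$ satisfies $\xi(\Omega)\le2(n+1)\inrad(\Omega)$.
\end{theorem}

This gives a volume bound with a constant of order $n^{3/2}$, which Theorem~\ref{thm-vol} lowers to $n^{1/2}$. Theorem~\ref{thm-general} improves Irie's constant for every $n\ge2$, and shows that its order cannot be improved. Irie remarks in~\cite{I3} that little is known about the sharpness of his estimate.

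For convex bodies one also has $\xi(K)\le2\operatorname{width}(K)$. With Steinhagen's inequality~\cite{St}, this bounds $\xi(K)/\inrad(K)$ by $4\sqrt n$ for odd $n$, and by $4(n+1)/\sqrt{n+2}$ for even $n$. These bounds have the right order, but are not sharp for any $n\ge2$. With the Rogers--Shephard inequality~\cite{RS}, it gives Theorem~\ref{thm-vol} for convex bodies with $8$ in place of $8\sqrt2$. The content of that theorem is therefore in the non-convex case.

Two constants are left undetermined here. The first is $\kappa_n$ for $n\ge4$, where our bounds are asymptotic to $\sqrt2\,n$ and $\frac23(1+\sqrt3)\,n\approx1.82\,n$. The second is the best constant in Theorem~\ref{thm-vol}. For planar convex bodies, finding it is Wetzel's worm problem, which is open (see~\cite{BMP}).

\medskip
\noindent{\bf Notations:} A convex body is a compact convex set with non-empty interior. A smooth one is called strictly convex if its boundary has positive Gauss curvature. We write $h_T$ for the support function of $T$, $T^\circ$ for its polar body, and $\nu$ for the outer unit normal of $\partial\Omega$. The inradius $\inrad(\Omega)$ is the radius of a largest ball in $\Omega$. Chains and homology have rational coefficients.

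\medskip
\noindent{\bf Structure of Paper:} Section~\ref{sec-prelim} contains the definitions and an existence criterion for short trajectories (Theorem~\ref{thm-exist}). The results above are proved in Section~\ref{sec-proofs}, and the criterion in Section~\ref{sec-exist}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Minkowski billiards}\label{sec-mink}

Let $T$ be a smooth strictly convex body. The \emph{$T$-length} of a closed polygon $q_1\dots q_k$ is $\sum_j h_T(q_{j+1}-q_j)$, with cyclic indices. It does not change when $T$ is translated, so we assume that $0\in\operatorname{int}T$.

\begin{definition}
A \emph{periodic $T$-billiard trajectory} in a smooth domain $\Omega$ is a closed polygon contained in $\overline\Omega$, with vertices $q_1,\dots,q_k\in\partial\Omega$, $k\ge2$, $q_{j+1}\ne q_j$, whose momenta $p_j=\nabla h_T(q_{j+1}-q_j)$ satisfy
\begin{equation}\label{eq-reflect}
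p_{j-1}-p_j=\beta_j\,\nu(q_j),\qquad\beta_j>0 .
\end{equation}
The infimum of the $T$-lengths of these trajectories is $\xi_T(\Omega)$, and $\xi=\xi_B$.
\end{definition}

Up to time reversal, these are the proper trajectories of~\cite{AO}. For $T=B$, equation~\eqref{eq-reflect} is the usual law of reflection. As in~\cite{I3}, an edge may touch $\partial\Omega$ tangentially.

\subsection{Convex tables}

\begin{theorem}[Bezdek--Bezdek \cite{BB}]\label{thm-BB}
For a smooth convex body $K$, the number $\xi(K)$ is the least length of a closed polygon that cannot be translated into $\operatorname{int}K$.
\end{theorem}

For a non-smooth convex body we take this minimum as the definition of $\xi(K)$. By~\cite{BB}, it is the length of the shortest generalized billiard trajectory. The function $\xi$ is monotone and homogeneous on convex bodies, hence continuous in the Hausdorff metric.

\subsection{Escaping chains}

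We identify closed $m$-gons with points of $(\R^n)^m$, and write $\ev$ for the map that sends a polygon to its first vertex.

\begin{definition}
A singular $n$-chain $c$ in $(\R^n)^m$ is \emph{escaping} for $\Omega$ if:
\begin{itemize}
\item[(E1)] every polygon in the support of $c$ has a vertex outside $\overline\Omega$;
\item[(E2)] $\ev$ maps the support of $\partial c$ into $\R^n\setminus\Omega$, and $\ev_*c$ is non-zero in $H_n(\R^n,\R^n\setminus\{x_0\})$ for some $x_0\in\Omega$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm-exist}
Suppose that a smooth domain $\Omega$ has an escaping chain supported on polygons of $T$-length at most $L$. Then $\Omega$ has a periodic $T$-billiard trajectory with at most $n+1$ vertices and $T$-length at most $L$.
\end{theorem}

For $T=B$, criteria of this kind are due to Irie~\cite{I2,I3}. The proof in Section~\ref{sec-exist} adapts the approximation scheme of Benci and Giannoni~\cite{BG}, which Irie also uses, to a general $T$.

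\section{Proof of the main results}\label{sec-proofs}

\subsection{Bounding $\xi(\Omega)$ in terms of $\Vol(\Omega)$}

Put $T^*=\frac12(T-T)$ and $D=(T^*)^\circ$. Then $D$ is the unit ball of the norm $\|v\|=\frac12(h_T(v)+h_T(-v))$. For a compact set $A$, let
\[
\varrho(A)=\bigl(\Vol(A)/\Vol(D)\bigr)^{1/n}.
\]
We show that some curve of length comparable to $\varrho(A)$ does not fit into $A$. Marstrand~\cite{Ma} proved that a set covering all curves of unit length cannot have measure zero (see also~\cite{FO}). Here we need a constant independent of the dimension. We obtain it by intersecting a set repeatedly with its own translates, as in Szemer\'edi's cube lemma~\cite{Sz}.

\begin{proposition}\label{prop-worm}
Let $A\subset\R^n$ be compact, and let $a>\varrho(A)$. There is a closed polygon of $T$-length less than $8\sqrt2\,a$ whose vertex set has no translate contained in $A$.
\end{proposition}

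\begin{proof}
Every compact set $S$ satisfies $\int_{\R^n}\Vol(S\cap(S-v))\,dv=\Vol(S)^2$. Hence for each $r>0$ there is a vector $v$ with
\begin{equation}\label{eq-step}
\|v\|\le r,\qquad \varrho\bigl(S\cap(S-v)\bigr)\le\varrho(S)^2/r .
\end{equation}
Choose $\delta>0$ such that $A_0=A+\delta D$ has $\varrho(A_0)\le a$. Put
\[
r_1=2\sqrt2\,a,\qquad r_k=4^{2-k}\sqrt2\,a\quad(k\ge2).
\]
Applying~\eqref{eq-step} inductively, we find vectors $v_k$ with $\|v_k\|\le r_k$ such that the sets $A_k=A_{k-1}\cap(A_{k-1}-v_k)$ satisfy
\[
\varrho(A_k)\le4^{-k}\sqrt2\,a\qquad(k\ge1).
\]
Let $P_k=\{0,v_1\}+\dots+\{0,v_k\}$, so that $A_k=\{x: x+P_k\subset A_0\}$. If $x+P_k\subset A$, then $x+\delta D\subset A_k$, and so $\delta\le\varrho(A_k)$. For large $k$ this is impossible. Thus no translate of $P_k$ lies in $A$.

It remains to pass a short polygon through $P_k$. The $2$-gon through $P_1$ has $T$-length at most $2r_1$. Given a closed polygon $z_1\dots z_M$ through $P_{k-1}$, where $M=2^{k-1}$ is even, consider
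\[
z_1,\ z_1+v_k,\ z_2+v_k,\ z_2,\ z_3,\ z_3+v_k,\ \dots,\ z_M+v_k,\ z_M .
\]
This closed polygon passes through $P_k$. Its edge vectors are the old ones, together with $M/2$ copies of each of $v_k$ and $-v_k$. The $T$-length therefore increases by $M\|v_k\|$. At every stage it is less than
\[
2r_1+\sum_{k\ge2}2^{k-1}r_k=4\sqrt2\,a+4\sqrt2\,a. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-vol} and \ref{thm-mink}]
Apply Proposition~\ref{prop-worm} to $A=\overline\Omega$, and translate the resulting polygon so that its first vertex is $0$. Its translates by the points of a large cube form an escaping chain. By Theorem~\ref{thm-exist},
\begin{equation}\label{eq-master}
\xi_T(\Omega)\le8\sqrt2\,\bigl(\Vol(\Omega)/\Vol(D)\bigr)^{1/n}.
\end{equation}
For $T=B$ we have $D=B$. Since $B$ strictly contains a cube of side $2/\sqrt n$, Theorem~\ref{thm-vol} follows.

For general $T$, Kuperberg's inequality for symmetric bodies~\cite{Ku} gives $\Vol(D)\Vol(T^*)\ge\pi^n/n!$. The Rogers--Shephard inequality~\cite{RS} gives $\Vol(T^*)\le2^{-n}\binom{2n}{n}\Vol(T)\le2^n\Vol(T)$. Substituting these in~\eqref{eq-master} proves Theorem~\ref{thm-mink}.
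\end{proof}

\subsection{Bounding $\xi(K)$ in terms of $\inrad(K)$}

The proof averages over the orders in which a polygon can meet the supporting hyperplanes of the inscribed ball. For the regular simplex, the auxiliary polygons below are those that occur in Balitskiy's study of the simplex and the permutohedron~\cite{Ba}.

\begin{proof}[Proof of Theorem \ref{thm-convex}]
Write $c_n=2\sqrt3\,(n+1)/\sqrt{n+2}$, and assume that $B$ is a largest ball in $K$. The origin lies in the convex hull of $\partial K\cap\partial B$. By Carath\'eodory's theorem there are unit vectors $u_1,\dots,u_m$, with $2\le m\le n+1$, and weights $\lambda_i>0$ such that
\[
\sum\lambda_i=1,\qquad\sum\lambda_iu_i=0,\qquad K\subset\{x:\langle u_i,x\rangle\le1\text{ for all }i\}.
\]
Define $p_1,\dots,p_m$ by $p_i-p_{i-1}=\lambda_iu_i$ (cyclically) and $\sum p_i=0$. Put $V=\frac1m\sum|p_i|^2$. For any points $q_1,\dots,q_m$, summation by parts gives
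\begin{equation}\label{eq-parts}
\sum\lambda_i\langle u_i,q_i\rangle=\sum\langle p_i,q_i-q_{i+1}\rangle .
\end{equation}
Take the closed polygon with $q_i-q_{i+1}=p_i/(mV)$. For every translate of it, the right side of~\eqref{eq-parts} equals $1$. Hence no translate lies in $\operatorname{int}K$, and
\begin{equation}\label{eq-CS}
\xi(K)\le\frac{\sum|p_i|}{mV}\le V^{-1/2}.
\end{equation}

Now order the pairs $(\lambda_i,u_i)$ uniformly at random, and put $S=\sum\lambda_i^2$. Since $\sum\lambda_iu_i=0$, we have $\sum_{i\ne j}\langle\lambda_iu_i,\lambda_ju_j\rangle=-S$. So the sum of $d$ randomly chosen distinct terms $\lambda_iu_i$ has mean square norm
\[
\frac dm S-\frac{d(d-1)}{m(m-1)}S=\frac{d(m-d)}{m(m-1)}S .
\]
As $V=m^{-2}\sum_{i<j}|p_j-p_i|^2$ and $S\ge1/m$, we obtain
\begin{equation}\label{eq-mean}
\mathbb E V=\frac{S}{m^3(m-1)}\sum_{d=1}^{m-1}d(m-d)^2=\frac{m+1}{12m}\,S\ge\frac{m+1}{12m^2}\ge c_n^{-2}.
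\end{equation}
Some ordering has $V\ge c_n^{-2}$, and~\eqref{eq-CS} gives $\xi(K)\le c_n$.

Suppose that $\xi(K)=c_n$. Then equality holds throughout~\eqref{eq-mean}, and in~\eqref{eq-CS} for every ordering. Hence $m=n+1$, all $\lambda_i$ equal $1/m$, and for every ordering the numbers $|p_i|$ are equal. In this case $p_m=m^{-2}\sum_j j\,u_j$, and the equation $|p_m|=|p_m-u_m/m|$ reads
\[
\sum_{j=1}^m j\,\langle u_j,u_m\rangle=\frac m2 .
\]
Exchanging two indices $j,k<m$ shows that $\langle u_j,u_m\rangle=\langle u_k,u_m\rangle$. Any of the vectors can be placed last, so $\langle u_i,u_j\rangle=-1/n$ for all $i\ne j$. The half-spaces $\langle u_i,x\rangle\le1$ thus cut out a regular simplex $\Delta\supset K$ of inradius $1$.

Finally we show that $\xi(\Delta)\ge c_n$. By symmetry and~\eqref{eq-mean}, we have $|p_i|=1/c_n$ for every $i$ and every ordering. Let $P$ be a closed polygon that cannot be translated into $\operatorname{int}\Delta$. The vectors $(\langle u_i,x\rangle)_i$, $x\in\R^n$, fill the hyperplane of vectors with sum zero. Therefore $\frac1m\sum_i\max_{q\in P}\langle u_i,q\rangle\ge1$. Choose maximizing vertices $q_i$, and relabel so that they occur in order along $P$. Then~\eqref{eq-parts} gives
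\[
1\le\sum\langle p_i,q_i-q_{i+1}\rangle\le\operatorname{length}(P)/c_n. \qedhere
\]
\end{proof}

\subsection{Bounding $\xi(\Omega)$ in terms of $\inrad(\Omega)$}

Here we prove the upper bounds in Theorem~\ref{thm-general}. Like Irie~\cite{I2}, we join the vertices of a fine triangulation to nearby exterior points. The gain comes from visiting these points in a good order, which rational coefficients make possible.

Fix $\delta>0$ and put $R=\inrad(\Omega)+2\delta$. Take a cube $Q\supset\Omega$ whose boundary is at distance more than $R$ from $\Omega$. Triangulate it into simplices of diameter at most $\delta$. For every vertex $a$, choose $y_a\notin\overline\Omega$ with $|y_a-a|\le R-\delta$. For a simplex $\sigma$, the set
\[
Y_\sigma=\conv\{y_a:a\text{ is a vertex of }\sigma\}
\]
lies within distance $R$ of every point of $\sigma$. Any $k$ points in a ball of radius $R$ satisfy $\sum_{i<j}|y_i-y_j|^2\le k^2R^2$. Consequently,
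\begin{equation}\label{eq-avdist}
\text{the mean of their mutual distances is at most }R\sqrt{2k/(k-1)} .
\end{equation}

\begin{lemma}\label{lem-carrier}
Let $\phi$ be an augmentation-preserving chain map from the oriented simplicial chains of $Q$ to the singular chains of $(\R^n)^{n+1}$, with each $\phi(\sigma)$ supported in $(Y_\sigma)^{n+1}$. Suppose that, for every $n$-simplex $\sigma$, the polygons in the support of $\phi(\sigma)$ have a vertex outside $\overline\Omega$ and length at most $L$. Then $\xi(\Omega)\le L$.
\end{lemma}

\begin{proof}
Let $c$ be the image under $\phi$ of the fundamental chain of $Q$. It satisfies (E1). Both $\ev_*\phi$ and the inclusion of $Q$ are carried by the convex sets $\sigma+RB$, which miss $\Omega$ when $\sigma\subset\partial Q$. By the acyclic carrier theorem, they induce the same map $H_n(Q,\partial Q)\to H_n(\R^n,\R^n\setminus\Omega)$. This gives (E2), and Theorem~\ref{thm-exist} applies.
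\end{proof}

A \emph{word} is a sequence $w=(a_0\dots a_k)$ of vertices of one simplex, with repetitions allowed. Its boundary is the alternating sum of the words obtained by deleting one letter. The operator $\Alt$ sends an oriented simplex to the signed average of all orderings of its vertices. It commutes with the boundary.

For $b>k$ we turn $w$ into a singular simplex $[w]_b$ in $(\R^n)^b$. Given barycentric coordinates $\lambda$, let $Y$ be the step function on $[0,1]$ that takes the values $y_{a_0},\dots,y_{a_k}$ on consecutive intervals of lengths $\lambda_0,\dots,\lambda_k$. Set
\[
[w]_b(\lambda)=(z_0,\dots,z_{b-1}),\qquad z_i=\int_0^1Y\Bigl(\frac{i+t}{b}\Bigr)\,dt .
\]
This construction commutes with the boundary, and has two further properties.
\begin{itemize}
\item Since $Y$ has at most $k<b$ jumps, some $z_i$ equals one of the $y_a$. It thus lies outside $\overline\Omega$.
\item The length of $z_0\dots z_{b-1}$, as an open or as a closed polygon, is at most the corresponding length of $y_{a_0}\dots y_{a_k}$. Indeed, for each $t$ the points $Y((i+t)/b)$ occur in the order of the word, and length is a convex function of the vertices.
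\end{itemize}
We now construct $\phi$ in three cases. In each of them, letting $\delta\to0$ gives the bound claimed in Theorem~\ref{thm-general}.

\medskip
\noindent{\bf The case $n=2$.} Take $\phi(\sigma)=[\Alt\sigma]_3$. By~\eqref{eq-avdist}, we may use $L=3\sqrt3\,R$.

\medskip
\noindent{\bf The case $n=3$.} Take $\phi(\sigma)=[\Alt\sigma]_4$ when $\dim\sigma\le2$. Let $\sigma$ be a tetrahedron. Each pair of its vertices is adjacent in two of the three closed tours through them. By~\eqref{eq-avdist}, we can label the vertices $0,1,2,3$ so that the closed polygon $y_0y_1y_2y_3$ has length at most $L=4\sqrt{8/3}\,R$. Orient $\sigma$ by this labelling, and put
\[
\begin{split}
\theta=\tfrac18\bigl(&(0123)-(1230)+(2301)-(3012)\\
&+(3210)-(2103)+(1032)-(0321)\bigr).
\end{split}
\]
All eight words describe the chosen tour. The part of $\partial\theta-\Alt(\partial\sigma)$ that omits the letter $3$ is
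\[
\begin{split}
\tfrac1{24}\bigl(-2(012)+(120)&+(201)+2(210)-(102)-(021)\bigr)\\
&=\tfrac1{24}\,\partial\bigl((0120)+(0210)-(2012)-(2102)\bigr).
\end{split}
\]
A cyclic relabelling changes the signs of both $\theta$ and $\Alt\sigma$, so the other three parts have the same form. Subtracting these corrections from $\theta$, we get a combination $\theta'$ of words with $\partial\theta'=\Alt(\partial\sigma)$. Each correcting word runs once around a triangle, so its closed length is also at most $L$. Take $\phi(\sigma)=[\theta']_4$.

\medskip
\noindent{\bf General $n$.} For $b\in\{1,3\}$, let $X_b(\sigma)\subset(Y_\sigma)^b$ be the set of $b$-tuples whose length as an open polygon is at most $2\sqrt3\,R$. This set is convex and increases with $\sigma$. We define a chain map $\phi_b$ with $\phi_b(\sigma)$ supported in $X_b(\sigma)$.

For a vertex $a$, put $\phi_b(a)=[a]_b$. For an edge $\sigma$, put $\phi_3(\sigma)=[\Alt\sigma]_3$. For a triangle $\sigma=a_0a_1a_2$, labelled so that $|y_{a_0}-y_{a_2}|$ is the largest of the three distances, put
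\[
\phi_3(\sigma)=\tfrac12\bigl([a_0a_1a_2]_3-[a_2a_1a_0]_3\bigr).
\]
Its boundary is $\phi_3(\partial\sigma)$, and it is supported in $X_3(\sigma)$ by~\eqref{eq-avdist}. Extend $\phi_b$ to the simplices of dimension at least $b$ by the acyclic carrier theorem. If $\dim\sigma<b$, every tuple in the support of $\phi_b(\sigma)$ has an entry outside $\overline\Omega$.

Let $t=\lfloor(n+1)/3\rfloor$ and $m=n+1-2t$. Write $n+1=b_1+\dots+b_m$, with $t$ of the terms equal to $3$ and the others equal to $1$. Order the vertices of $Q$. Let $\phi$ be the composition of the $m$-fold Alexander--Whitney diagonal, the map $\phi_{b_1}\otimes\dots\otimes\phi_{b_m}$, and the cross product. For an $n$-simplex $\sigma$, the chain $\phi(\sigma)$ is a sum of terms
\[
\pm\,\phi_{b_1}(\sigma_1)\times\dots\times\phi_{b_m}(\sigma_m),
\]
where the $\sigma_j$ are faces of $\sigma$ and $\sum\dim\sigma_j=n$. In each term some $j$ has $\dim\sigma_j<b_j$, so every polygon has a vertex outside $\overline\Omega$. Each polygon consists of $m$ blocks, joined by $m$ edges of length at most $2R$. Lemma~\ref{lem-carrier} therefore applies with
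\[
L=2mR+2\sqrt3\,tR=\bigl(2(n+1)-(4-2\sqrt3)t\bigr)R. \tag*{$\square$}
\]

\subsection{Domains with no short trajectories}

We complete the proof of Theorem~\ref{thm-general}. The domain is a smoothed complement of $n+1$ convex obstacles. Any $n$ of the obstacles have a common point, which forces each periodic trajectory to visit all of them.

We work in the $n$-dimensional space $\{x\in\R^{n+1}:\sum x_i=0\}$. Fix $0<\eps<\frac12$ and $\tau=\eps/\log n$, and put
\[
m_i(x)=\min_{j\ne i}(x_i-x_j),\qquad
f_i(x)=\eps x_i-\tau\log\sum_{j\ne i}e^{(x_j-x_i)/\tau}.
\]
The function $f_i$ is smooth and concave, and
\begin{equation}\label{eq-fi}
m_i(x)+\eps x_i-\eps\le f_i(x)\le m_i(x)+\eps x_i\le\langle\nabla f_i(x),x\rangle .
\end{equation}
Let $\chi$ be a smooth function that vanishes on $(-\infty,1-\eps]$, has $\chi'>0$ on $(1-\eps,\infty)$, and satisfies $\chi(1)=1$. Define
\[
G=\sum_i\chi\circ f_i,\qquad\Omega=\{G<1\}.
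\]
On $\overline\Omega$ we have $f_i\le1$ for all $i$. Applying~\eqref{eq-fi} to the largest coordinate, for which $m_i\ge0$, gives
\begin{equation}\label{eq-bounded}
\eps x_j\le1+\eps\qquad\text{for all }x\in\overline\Omega\text{ and all }j .
\end{equation}
Moreover, $G(0)=0$, and $\langle\nabla G(x),x\rangle>0$ wherever $G>0$. Hence $\Omega$ is a star-shaped smooth domain.

Let $w_i=e_i-\frac1{n+1}(1,\dots,1)$. If $x_i$ is the largest coordinate of $x$, then $f_i(x+(1+\eps)w_i)\ge1$ by~\eqref{eq-fi}. Therefore
\begin{equation}\label{eq-inrad}
\inrad(\Omega)\le(1+\eps)\sqrt{n/(n+1)} .
\end{equation}

Let $q_1\dots q_k$ be a periodic billiard trajectory, and let $\ell$ be its length. We claim that for each $i$ some vertex $y^i$ has $f_i(y^i)>1-\eps$. Suppose that this fails for an index $l$. Then each $\nu(q_j)$ is a non-negative combination of the vectors $\nabla f_i(q_j)$ with $i\ne l$. For large $s$, the point $v=-sw_l$ has $f_i(v)\ge1$ for all $i\ne l$. Concavity gives $\langle\nabla f_i(q_j),q_j-v\rangle\le0$ for these $i$. By~\eqref{eq-reflect},
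\[
\ell=\sum_j\langle p_j,q_{j+1}-q_j\rangle=\sum_j\beta_j\langle\nu(q_j),q_j-v\rangle\le0 .
\]
This contradiction proves the claim.

By~\eqref{eq-fi} and~\eqref{eq-bounded}, we have $m_i(y^i)>-2\eps$. Every vertex $y$ is within $\ell/2$ of each $y^i$, so $y_i-y_j\ge-\ell-1$ for all $i,j$. Summing over $i$ gives $y_j\le\ell+1$. Using~\eqref{eq-fi} again, we get $m_i(y^i)\ge1-\eps(\ell+2)$. Hence, for $i\ne j$,
\[
\sqrt2\,|y^i-y^j|\ge\langle y^i-y^j,e_i-e_j\rangle\ge2\bigl(1-\eps(\ell+2)\bigr).
\]
The trajectory passes through all the points $y^i$, so $\ell\ge\sqrt2\,(n+1)(1-\eps(\ell+2))$. It follows that
\[
\xi(\Omega)\ge\frac{\sqrt2\,(n+1)(1-2\eps)}{1+\sqrt2\,(n+1)\eps}.
\]
Dividing by~\eqref{eq-inrad} and letting $\eps\to0$ gives the lower bound for $\kappa_n$.\qed

\section{From escaping chains to trajectories}\label{sec-exist}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
We replace the wall by a steep potential and discretize time. Below, $C$ denotes positive constants that do not depend on the parameters $\eps$ and $N$.

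Let $\rho$ be a smooth compactly supported function on $\R^n$ that is positive on $\Omega$ and equals the distance to $\partial\Omega$ near the boundary, inside $\overline\Omega$. Put $Z=-\nabla\rho$, so that $Z=\nu$ on $\partial\Omega$, and put $U=\rho^{-2}$ on $\Omega$.

Let $E_0=h_T^2/2$. Let $E$ be its mollification by an even kernel supported in $\eps B$. Since $T$ is smooth and strictly convex,
\[
C^{-1}I\le\nabla^2E\le CI,\qquad 0\le E-E_0\le C\eps^2,\qquad|\nabla E-\nabla E_0|\le C\eps .
\]
For $q=(q_i)_{i\in\mathbb Z/N}\in(\R^n)^N$, put $v_i=N(q_{i+1}-q_i)$, and write $\av$ for the average over $i$. Define
\[
f(q)=\av E(v_i)-\eps\av U(q_i)\quad\text{on }\Omega^N,
\]
and $f=-\infty$ elsewhere. For real $a$, the set $\{f\ge a\}$ is a compact subset of $\Omega^N$.

\medskip
\noindent{\bf Step I: a critical point.}
Put $\Psi(q)=\bigl(q_0,(\av h_T(v_i)^2)^{1/2}\bigr)\in\R^{n+1}$. Let $c$ be the escaping chain, and let $x_0$ be as in (E2). Note that $h_T(q_j-q_0)\le\av h_T(v_i)$. We can therefore fix $s_0>0$, independent of $N$, such that every $q$ mapped by $\Psi$ into the ray
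\[
J=\{x_0\}\times(-\infty,s_0]
\]
has all its entries in a fixed closed ball inside $\Omega$. Put $a=s_0^2/4$. For small $\eps$, we have $f>a$ on $\Psi^{-1}(x_0,s_0)$, and $f<a$ on constant sequences.

Parametrize a polygon $z$ by $\R/\mathbb Z$ with constant $T$-speed, starting at its first vertex. Let $\Gamma(z)\in(\R^n)^N$ be its sample at the times $i/N$. The map $\Gamma$ is continuous. By (E1) and compactness, for all large $N$ it maps the support of $c$ outside $\Omega^N$. Let $\hat c$ be the image of $c\times[0,1]$ under
\[
(z,s)\mapsto(1-s)(\ev z,\dots,\ev z)+s\,\Gamma(z).
\]
On $\hat c$ we have $h_T(v_i)\le L$, and hence $f<b:=L^2/2+C\eps^2$.

The part $s=0$ of $\partial\hat c$ consists of constant sequences. The rest of $\partial\hat c$ lies outside $\Omega^N$, by (E1) and (E2). Thus $f<a$ on $\partial\hat c$. Moreover, $\Psi_*\partial\hat c$ meets $J$ only along the part $s=0$, which is $\pm\ev_*c\times\{0\}$. By (E2), this part crosses $J$ with non-zero multiplicity. So $\Psi_*\hat c$ is non-zero in $H_{n+1}(\R^{n+1},\R^{n+1}\setminus\{(x_0,s_0)\})$. It follows that $a<b$ and
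\[
H_{n+1}(\{f<b\},\{f<a\})\ne0 .
\]
The strict inequalities used here persist when a small linear function is added to $f$, and we can choose it so that $f$ becomes a Morse function. The perturbed function has a critical point of index $n+1$ with value in $[a,b]$. Letting the perturbation tend to zero, we obtain a critical point $q$ of $f$, with $a\le f(q)\le b$ and Morse index at most $n+1$.

\medskip
\noindent{\bf Step II: estimates.}
With $p_i=\nabla E(v_i)$, the critical point equation is
\begin{equation}\label{eq-EL}
p_{i-1}-p_i=\frac\eps N\nabla U(q_i)=\mu_iZ(q_i),\qquad\mu_i=\frac{2\eps}{N\rho(q_i)^3}.
\end{equation}
Put $M=\sum\mu_i$ and $W=\eps\av U(q_i)$. Pairing~\eqref{eq-EL} with $Z(q_i)$ and summing gives
\[
\sum\mu_i|Z(q_i)|^2=\sum\langle p_i,Z(q_{i+1})-Z(q_i)\rangle\le C\bigl(1+\av E(v_i)\bigr).
\]
We have $|Z|=1$ near $\partial\Omega$, and $\rho$ is bounded below on the rest of $\Omega$. Since $\av E(v_i)\le b+W$, it follows that $M\le C(1+W)$. H\"older's inequality gives $W\le\eps^{1/3}M^{2/3}$. Hence
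\[
M\le C,\qquad W\le C\eps^{1/3},\qquad\av E(v_i)\le C .
\]
By~\eqref{eq-EL}, the sequences $(p_i)$ and $(v_i)$ have total variation at most $C$. Their terms are therefore bounded by $C$ as well.

Let $d=\min_i\rho(q_i)$. Consecutive values of $\rho(q_i)$ differ by at most $C/N$, so
\[
W\ge\eps\int_0^1(d+Ct)^{-2}\,dt=\frac{\eps}{d(d+C)}.
\]
Thus $d\ge\eps/C$, uniformly in $N$. Let $H$ be the Legendre transform of $E$, so that $\nabla H(p_i)=v_i$. By~\eqref{eq-EL} and Taylor's formula, consecutive values of the energy $H(p_i)+\eps U(q_i)$ differ by $O_\eps(N^{-2})$. We choose $N=N(\eps)\ge1/\eps$ so large that the energy varies by at most $\eps$.

\medskip
\noindent{\bf Step III: the limit.}
Let $q^\eps\colon\R/\mathbb Z\to\R^n$ be the piecewise linear interpolation of $(q_i)$, and let $\mu^\eps=\sum\mu_i\delta_{i/N}$. We use the Arzel\`a--Ascoli and Helly theorems. Along a sequence $\eps\to0$, the loops $q^\eps$ converge uniformly to a Lipschitz loop $\gamma$ in $\overline\Omega$, their derivatives converge boundedly almost everywhere to $\dot\gamma$, and $\mu^\eps$ converges weakly to a measure $\mu$. For each $\eta>0$,
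\begin{equation}\label{eq-conc}
\sum_{\rho(q_i)\ge\eta}\mu_i\le2\eps/\eta^3\longrightarrow0 .
\end{equation}
Hence $\mu$ is supported on $\gamma^{-1}(\partial\Omega)$. By~\eqref{eq-EL}, the function $p=\nabla E_0(\dot\gamma)$ satisfies
\begin{equation}\label{eq-limit}
dp=-\nu(\gamma)\,d\mu
\end{equation}
in the sense of distributions.

The step functions with values $H(p_i)=\langle p_i,v_i\rangle-E(v_i)$ converge almost everywhere to $E_0(\dot\gamma)$, because $E_0$ is homogeneous of degree two. Since $W\to0$, Step~II shows that $E_0(\dot\gamma)$ equals a constant $e$ almost everywhere. Also $e=\lim f(q)$, so $a\le e\le L^2/2$. Thus $\gamma$ is non-constant, and its $T$-length is $\sqrt{2e}\le L$.

\medskip
\noindent{\bf Step IV: the number of bounces.}
Let $\psi$ be a smooth function on $\R/\mathbb Z$ with $\int\psi^2\,d\mu>0$. Consider the variation $w_i=\psi(i/N)Z(q_i)$. We have $N|w_{i+1}-w_i|\le C_\psi$ and
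\[
\nabla^2U=6\rho^{-4}Z\otimes Z-2\rho^{-3}\nabla^2\rho .
\]
Therefore
\[
d^2f(w,w)\le C_\psi-3\sum_i\mu_i\,\psi(i/N)^2\,\frac{|Z(q_i)|^4}{\rho(q_i)} .
\]
By~\eqref{eq-conc}, the right side tends to $-\infty$.

Suppose that the support of $\mu$ contains $n+2$ points. Then we can choose $n+2$ such functions $\psi$ with disjoint supports. For large $N$, the corresponding variations are orthogonal with respect to $d^2f$. This contradicts the bound on the Morse index. Hence $\mu$ is a sum of at most $n+1$ atoms.

By~\eqref{eq-limit}, $p$ is constant between the atoms, and so is $\dot\gamma$. Thus $\gamma$ is a closed polygon in $\overline\Omega$ with at most $n+1$ vertices, all on $\partial\Omega$. Since $p=\sqrt{2e}\,\nabla h_T(\dot\gamma)$, equation~\eqref{eq-limit} at each atom is the reflection law~\eqref{eq-reflect}.
\end{proof}

\end{document}
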